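\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\textsf{Values of Words on $SL_n$ over Finite Fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A word $w$ in a free group defines a class function on every finite group: the distribution of $w$ evaluated at random elements. For the commutator this function is a sum of character ratios, and that is how one knows it to be nearly uniform on simple groups. For a general word there is no such formula, and the known lower bounds on the proportion of $SL_n(\Fq)$ covered by its values are exponentially small in $n$.

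We show that if $w$ is not a proper power and $n$ is large in terms of $w$, then, over \emph{every} field, \emph{every} regular matrix in $SL_n$ is a value of $w$.

Two consequences follow. The proportion of $SL_n(\Fq)$ covered by $w$ tends to $1$ as $n\to\infty$, uniformly in $q$. Moreover, for each large $n$ the word map has geometrically irreducible generic fiber, so the distribution of $w$ tends to the uniform one as $q\to\infty$. All of these statements fail for proper powers.

The proof links three monomial representations of the free group in a loop, in such a way that the characteristic polynomial of $w$ depends linearly on one of the links.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Let $G$ be a finite group and let $w$ be a word in the free group $F$ on $x_1,\dots,x_d$. Substitution gives a map $w:G^d\to G$, whose image we denote by $w(G)$. The probability $P_w(g)$ that a uniformly random tuple is sent to $g$ is a class function of $g$, with expansion
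\begin{equation}\label{expansion}
P_w=\frac{1}{|G|}\sum_{\pi\in\widehat G}\overline{a_\pi(w)}\,\chi_\pi,
\qquad a_\pi(w)=\mathbb E\,\chi_\pi(w(x_1,\dots,x_d)).
\end{equation}
The basic question about this function is the following.

\smallskip
\textbf{Problem.} For which words does $w(G)$ fill almost all of $G$, and for which is $P_w$ close to the uniform distribution $U$?
\smallskip

We consider it for $G=SL_n(\Fq)$, beginning with the case that is best understood.

\subsection{\textbf{The Commutator Example}}

For $w=[x_1,x_2]$, Frobenius found that $a_\pi(w)=1/\dim(\pi)$, so that
\[
|G|\cdot P_w(g)=\sum_{\pi\in\widehat G}\frac{\chi_\pi(g)}{\dim(\pi)}.
\]
Sums of character ratios like this one are the subject of the harmonic analysis on $GL_n(\Fq)$ developed by Gurevich and Howe \cite{GH}. Character methods show that every element of a non-abelian finite simple group is a commutator \cite{LOST}, and that $P_w$ is close to $U$ when the group is large \cite{GS}.

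\subsection{\textbf{Harmonic Analysis of a General Word}}

For a general word the coefficients in (\ref{expansion}) are unknown. Those attached to bounded tensor rank, in the sense of \cite{GH}, can be studied as $n\to\infty$. They govern local statistics, such as the number of fixed vectors \cite{EPS}, but they are too few to determine the size of $w(G)$.

There is one evident obstruction. If $w=u^j$ with $j\geq2$, then all values of $w$ are $j$-th powers. In small rank there are further obstructions to surjectivity \cite{JLO}. Shalev conjectured \cite{Sh} that in large rank there are none: a word that is not a proper power should be surjective on every finite simple group of large enough rank.

\subsection{\textbf{Words that are not Powers}}

Call a matrix \emph{regular} if it has a cyclic vector, i.e., if all its eigenspaces over the algebraic closure are lines. In this note we prove that, for $SL_n$, Shalev's prediction is correct on all regular matrices, and that the field plays no role.

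\begin{mainthm}
Suppose $w\neq1$ is not a proper power, and $n$ is large enough in terms of $w$. Then, for every field $K$, every regular matrix in $SL_n(K)$ lies in $w(SL_n(K))$.
\end{mainthm}

This answers the first half of the Problem for $SL_n(\Fq)$ as $n\to\infty$. Applied to the function field of $SL_n$, it also answers the second half for large $n$ as $q\to\infty$.

\section{\textbf{Information on the Values of a Word}}\label{S-results}

From now on, $w\neq 1$ is a word that is not a proper power.

\subsection{\textbf{Regular Values}}

\begin{theorem}\label{T-reg}
There is $n_0=n_0(w)$ such that, for every $n\geq n_0$, every field $K$ and every regular $g\in SL_n(K)$, the equation $w(x_1,\dots,x_d)=g$ has a solution in $SL_n(K)^d$.
\end{theorem}

In particular, every monic polynomial of degree $n$ with constant term $(-1)^n$ is the characteristic polynomial of a value of $w$. Theorem \ref{T-reg} is derived in Section \ref{S-derive}, with the tools of Section \ref{S-tools}.

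\subsection{\textbf{The Size of the Image}}

\begin{theorem}\label{T-size}
We have
\[
\lim_{n\to\infty}\ \inf_q\ \frac{|w(SL_n(\Fq))|}{|SL_n(\Fq)|}=1 .
\]
\end{theorem}

\subsection{\textbf{The Distribution}}

\begin{theorem}\label{T-dist}
Fix $n\geq n_0$. Over every field, the morphism $w:SL_n^d\to SL_n$ has a rational section, and its generic fiber is geometrically irreducible. On $SL_n(\Fq)$,
\[
\|P_w-U\|_{TV}=O(q^{-1/2}),
\]
with an implied constant depending only on $w$ and $n$.
\end{theorem}

Theorems \ref{T-size} and \ref{T-dist} are deduced from Theorem \ref{T-reg} in Section \ref{S-back}. All three fail for every proper power (Remark \ref{R-powers}).

\subsection{\textbf{Perspective}}

\subsubsection{\textbf{Comparison with the Literature}}

Borel \cite{Bo} proved that every non-trivial word is dominant on $SL_n$. Dominance gives no information on a prescribed matrix, and little information on rational points. Already for $K=\mathbb C$, Theorem \ref{T-reg} adds that the complement of the image has codimension at least three.

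Over finite fields, Larsen \cite{La} showed that $|w(G)|\geq|G|^{1-o(1)}$ for simple groups $G$. Larsen and Shalev \cite{LS} obtained a proportion $c/\mathrm{rank}$ outside the linear and unitary families. For $SL_n(\Fq)$, the best general bound we know is the proportion $q^{-n/4-O(\log n)}$ of Nikolov and Pyber \cite{NP}. Schneider and Thom \cite{ST} proved that $w(G)$ becomes dense in the normalized rank metric. These results allow $w$ to be a power, so none of them can give a proportion tending to $1$.

Near uniformity is known for special words, notably the commutator \cite{GS} and products of two words in disjoint variables \cite{LST}. The connection between uniformity and irreducibility of fibers appears in \cite{BK,LST}.

\subsubsection{\textbf{Ingredients and Limits}}

Our construction uses the free differential calculus of Fox \cite{Fo}. Monomial matrices and the cohomology of finite covers were applied to word maps in \cite{ST}. Moving a characteristic polynomial by a rank one perturbation is the pole assignment method of control theory \cite{Wo}, and Proposition \ref{P-span} uses Kronecker's classical argument on Hankel matrices. The new point is a way to carry out pole assignment exactly, although each change of a letter changes the word in many places.

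We do not prove Shalev's conjecture in full, since non-regular matrices are reached only in part. We also do not treat other classical groups, or uniformity for fixed $q$.

\section{\textbf{Back to the Distribution of a Word}}\label{S-back}

In this section we assume Theorem \ref{T-reg}.

\subsection{\textbf{Deriving the Size of the Image}}

Let $g$ be uniform in $SL_n(\Fq)$, and view $\Fq^n$ as an $\Fq[t]$-module through $g$. Let $\tau$ be a module of dimension $s$ on which $t$ is invertible. For $s<n$, the group is transitive on injective maps $\Fq^s\to\Fq^n$. Hence
\begin{equation}\label{count}
\mathbb E\,\#\{\text{embeddings of }\tau\text{ in }\Fq^n\}=1 .
\end{equation}
For $s=n$ the expectation is at most $q-1$. So $\tau$ occurs as a submodule with probability at most $(q-1)/|\Aut\tau|$.

Below, $P\neq t$ runs over monic irreducible polynomials. If $g$ is not regular, then some $(\Fq[t]/P)^2$ occurs. The probability of this is at most $\sum_P(q-1)/|GL_2(\mathbb F_{q^{\deg P}})|=O(q^{-2})$, uniformly in $n$. It is therefore enough to prove Theorem \ref{T-size} for each fixed $q$.

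Fix $q$ and $\varepsilon>0$, and let $f$ be the characteristic polynomial of $g$. We can choose $r$, $m_1\geq n_0$ and $m_2$ so that, for large $n$, each of the following holds with probability at least $1-\varepsilon$.
\begin{enumerate}
\item The module is a sum of at most $r$ cyclic modules.
\item No $P$ of degree at least $m_1$ divides $f$ twice.
\item For each $\delta\in\Fq^*$ there are at least $r$ simple submodules with dimension in $[m_1,m_2]$ on which $g$ has determinant $\delta$.
\end{enumerate}
For (1), apply the bound to $(\Fq[t]/P)^{r+1}$. For (2), apply it to $(\Fq[t]/P)^2$ and $\Fq[t]/P^2$; each occurs with probability $O_q(q^{-2\deg P})$. For (3), let $Z$ count these submodules. By (\ref{count}), $\mathbb EZ=\mu:=\sum_P(q^{\deg P}-1)^{-1}$, summed over the relevant $P$. Two distinct simple submodules span a direct sum, so (\ref{count}) also gives $\mathbb EZ^2=\mu+\mu^2$. By the prime polynomial theorem in progressions modulo $t$, we have $\mu\to\infty$ as $m_2\to\infty$. Chebyshev's inequality now gives (3).

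Suppose (1)--(3) hold. Write the module as a sum $V_1\oplus V_2\oplus\cdots$ of at most $r$ cyclic modules, with $V_1$ corresponding to the minimal polynomial. By (2), the submodules in (3) are direct summands of $V_1$, and their types occur nowhere else. For each $i\geq2$, move one of them from $V_1$ to $V_i$, chosen to make the determinant on $V_i$ equal to $1$. All summands are now cyclic of determinant $1$. They have dimension at least $n_0$, provided $n/r-rm_2\geq n_0$. By Theorem \ref{T-reg} each is a value of $w$, hence so is $g$. This proves Theorem \ref{T-size}.

\begin{remark}\label{R-powers}
Consider a power $u^j$. Let $l$ be a prime dividing $j$, and let $q\equiv1\pmod l$. A matrix with a simple eigenvalue in $\Fq$ that is not an $l$-th power cannot be a $j$-th power. The two moments just computed, applied to eigenlines, show that for $n\geq3$ such matrices form a proportion at least $\frac13-O(\frac1q)$ of $SL_n(\Fq)$.
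\end{remark}

\subsection{\textbf{Deriving the Distribution}}

Let $K$ be the function field of $SL_n$ over a given field. The generic matrix is a regular element of $SL_n(K)$. So, by Theorem \ref{T-reg}, the generic fiber $X$ of $w$ has a $K$-point, which is a rational section.

The $K$-scheme $X$ is a localization of $SL_n^d$, hence integral and normal. Every element of $K(X)$ that is algebraic over $K$ therefore lies in the local ring of the $K$-point, and evaluation at that point shows that it lies in $K$. Thus $X$ is geometrically irreducible. Its dimension is $(d-1)(n^2-1)$.

Now work over $\Z$. The points of $SL_n$ whose fiber is geometrically irreducible of this dimension form a constructible set \cite[\S9]{EGA}. We have just seen that this set contains the generic point in every characteristic. So it contains all but a proportion $O(1/q)$ of $SL_n(\Fq)$. For $g$ in this set, the Lang--Weil estimate \cite{LW} gives $P_w(g)=(1+O(q^{-1/2}))U(g)$. As $\|P_w-U\|_{TV}=\sum_g\max(U(g)-P_w(g),0)$, Theorem \ref{T-dist} follows.

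\section{\textbf{The Fox Derivative and Monomial Representations}}\label{S-tools}

A $d$-tuple of invertible matrices is a representation of $F$. In any representation we write $W$ for the action of $w$. The statements of this section are proved in Appendix \ref{A-tools}.

\subsection{\textbf{Perturbing a Representation}}

Conjugating $w$, and permuting or inverting the letters, does not change its values. So we may assume that
\[
w=x_{i(1)}^{\varepsilon_1}\cdots x_{i(\ell)}^{\varepsilon_\ell},\qquad \varepsilon_j=\pm1,
\]
is cyclically reduced and begins with $x_1$. Let $g_j$ be the product of the first $j-1$ letters if $\varepsilon_j=1$, and of the first $j$ letters if $\varepsilon_j=-1$. In particular $g_1=1$. Put $I=\{j:i(j)=1\}$ and $m=|I|$.

If we replace each operator $x_i$ by $x_i'=u_ix_i$, then
\begin{equation}\label{product}
w(x')=\Big(\prod_{j=1}^{\ell}g_j\,u_{i(j)}^{\varepsilon_j}\,g_j^{-1}\Big)W,
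\end{equation}
where $g_j$ and $W$ are computed in the original representation. The linear part of (\ref{product}) is the \emph{Fox derivative}. For an $F$-module $E$ it is the map
\[
\partial:E^d\to E,\qquad \partial(N_1,\dots,N_d)=\sum_{j=1}^\ell\varepsilon_j\,g_j\cdot N_{i(j)} .
\]
We use it for $E=\Hom(V,V')$, with $g\cdot X=gXg^{-1}$. Taking $N_i=(x_i-1)\cdot X$ gives a telescoping sum, so
\begin{equation}\label{cobound}
(w-1)\cdot E\subset\partial(E^d).
\end{equation}

\subsection{\textbf{Separated Quotients}}

\begin{definition}
A finite quotient $Q$ of $F$ is \emph{$r$-separated} if the order $L$ of $w$ in $Q$ exceeds $2r$ and, for $j,j'\in I$ and $|k|\leq r$, the relation $g_jw^kg_{j'}^{-1}\in\langle w\rangle$ holds in $Q$ only when $j=j'=1$, or when $j=j'$ and $k=0$.
\end{definition}

The next lemma is the only place where we use that $w$ is not a power.

\begin{lemma}\label{L-sep}
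For every $r$ and every prime, there is an $r$-separated quotient whose order is a power of that prime.
\end{lemma}

All quotients $Q$ below have odd order and are at least $m^2$-separated. We call the cosets $c=\langle w\rangle p$ the \emph{cycles} of $Q$.

\begin{lemma}\label{L-private}
Given a cycle $c$ and at most $m$ other cycles, there is $p\in c$ such that none of the points $g_jp$, $j\in I\smallsetminus\{1\}$, lies in $c$ or in one of the other given cycles.
\end{lemma}

\subsection{\textbf{Monomial Families}}

A function $\kappa:Q\to\Z$ defines a representation $M_\kappa(z)$ of $F$ on $\Z[z^{\pm1}]^Q$ by
\[
x_1e_p=z^{\kappa(x_1p)}e_{x_1p},\qquad x_ie_p=e_{x_ip}\quad(i\neq1).
\]
The operator $W$ is block diagonal, with one block for each cycle. By (\ref{product}), the block of $c$ is a weighted cyclic shift with characteristic polynomial
\begin{equation}\label{kc}
t^L-z^{k_c},\qquad k_c=\sum_{j\in I}\varepsilon_j\sum_{p\in c}\kappa(g_j^{-1}p).
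\end{equation}
At every non-zero value of $z$, each $e_p$ with $p\in c$ is a cyclic vector for this block, and likewise for its transpose.

Let $\fP$ be the set of all integral powers of all primes, including negative powers and $1$.

\begin{lemma}\label{L-weights}
For every finite set $\Gamma\subset\mathbb Q^*$ there is $\kappa$ such that all $k_c$ are non-zero and $k_c/k_{c'}\notin\Gamma\fP$ for $c\neq c'$.
\end{lemma}

Let $\cE$ be a finite set of pairs $(a,b)$ of non-zero integers with $a/b\notin\fP$. We call $\kappa$ \emph{$\cE$-generic} if all $k_c$ are non-zero and $ak_c/(bk_{c'})\notin\fP$ for all $c,c'$ and all $(a,b)\in\cE\cup\{(1,1)\}$, apart from the case $(a,b)=(1,1)$, $c=c'$. By Lemma \ref{L-weights}, such $\kappa$ exist. When $\cE$ is empty we just say \emph{generic}.

\subsection{\textbf{Inverting the Fox Derivative}}

Let $V$ be a finite dimensional representation of $F$ over an algebraically closed field, and let $z_0$ be a non-zero element of the field. Say that a cycle \emph{resonates} with $V$ if its block in $M_\kappa(z_0)$ shares an eigenvalue with $W$ on $V$.

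\begin{lemma}\label{L-onto}
If at most $m+1$ cycles resonate with $V$, then $\partial$ is surjective on $\Hom(V,M_\kappa(z_0))$ and on $\Hom(M_\kappa(z_0),V)$.
\end{lemma}

This lets us invert $\partial$ in families, once and for all fields.

\begin{proposition}\label{P-pair}
There are monomial families $M_A(z)$ and $M_B(y)$, defined by generic functions on a $3$-group $Q_A$ and on a $5$-group $Q_B$, and an integer $H\geq1$, with the following properties. Put
\[
\cO_A=\Z[z^{\pm1}],\qquad\cO_B=\Z[y^{\pm1},(y^H-1)^{-1}].
\]
\begin{enumerate}
\item Over $\cO_A\otimes\cO_B$, the map $\partial$ has a linear right inverse on $\Hom(M_A,M_B)$ and on $\Hom(M_B,M_A)$.
\item For every field $K$, every $\alpha\in\Kb^*$ is an eigenvalue of $W$ on $M_A$ at some $\Kb$-point of $\cO_A$, and on $M_B$ at some $\Kb$-point of $\cO_B$.
\end{enumerate}
\end{proposition}

\subsection{\textbf{Prescribing the Outer Coefficients}}

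The links built from Proposition \ref{P-pair} will not move the first few and the last few coefficients of the characteristic polynomial. Those are set by the following families.

\begin{lemma}\label{L-outer}
Let $Q$ be $r$-separated, let $c_0=\langle w\rangle$, and let $\pi\in K[s]$ have degree at most $r$ and constant term $1$. By multiplying $x_1$ by a unipotent matrix, one obtains from $M_\kappa$ representations $M_{\kappa,\pi}^+$ and $M_{\kappa,\pi}^-$ over $K[z^{\pm1}]$ in which $W$ is block triangular. The diagonal blocks are unchanged, except that of $c_0$. This block is regular at every $z\neq0$, with characteristic polynomial
\[
t^L\pi(1/t)-z^{k_{c_0}}\quad\text{in }M^+_{\kappa,\pi},\qquad\qquad t^L-z^{k_{c_0}}\pi(t)\quad\text{in }M^-_{\kappa,\pi}.
\]
\end{lemma}

\subsection{\textbf{Specializing a Family}}

Let $M$ be one of $M_\kappa$, $M^\pm_{\kappa,\pi}$, taken over $K[z^{\pm1}]$. Let $h\in K[z]$ be monic and separable of degree $e$, with $h(0)\neq0$. Then $M/hM$ is a representation of dimension $e|Q|$ over $K$. Over $\Kb$ it is the direct sum of the $M(z_i)$, where $z_i$ runs over the roots of $h$.

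\begin{lemma}\label{L-special}
Let $\kappa$ be $\cE$-generic. There is a constant $C$, depending only on $w,Q,\kappa,\cE$, with the following property. For every field $K$, finite set $Z\subset\Kb$ and integer $e\geq C\log(|Z|+2)$, there is such an $h$, with no root in $Z$, for which
\begin{enumerate}
\item $F$ acts on $M/hM$ with determinant $1$;
\item the diagonal blocks of $W$ attached to distinct pairs $(z_i,c)$ have disjoint spectra, so that $W$ is regular;
\item no eigenvalue of $W$ lies in $Z$, and $\theta^a\neq\theta'^{\,b}$ for all eigenvalues $\theta,\theta'$ and all $(a,b)\in\cE$.
\end{enumerate}
\end{lemma}

\section{\textbf{Deriving the Regular Values}}\label{S-derive}

Fix a field $K$ and a monic $f\in K[t]$ of degree $n$ with $f(0)=(-1)^n$. Regular matrices with the same characteristic polynomial are conjugate under $GL_n(K)$, and this group preserves $w(SL_n(K))$. So it suffices to find one regular value of $w$ with characteristic polynomial $f$.

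We will choose representations $A,J,B$ of total dimension $n$, and perturb their direct sum by links
\[
A\to J\to B,\qquad A\to B,\qquad B\to A .
\]
The last link will change $W$ by an operator of rank one. The characteristic polynomial then depends linearly on the link $A\to B$. In this section all implied constants depend only on $w$, and $n$ is large in terms of $w$.

\subsection{\textbf{The Data Depending Only on the Word}}

Fix the families of Proposition \ref{P-pair}. For an integer $\nu\geq 1$, filter the two rings by
\[
\cO_A^{(u)}=\mathrm{span}\{z^i:|i|\leq\nu u\},\qquad
\cO_B^{(u)}=(y^H-1)^{-\nu u}\,\mathrm{span}\{y^i:|i|\leq\nu u(H+1)\}.
\]
These filtrations are increasing and multiplicative. Choose $\nu$ so that the matrices of $g_j^{\pm1}$, $g_j^{-1}g_{j'}$ and $W^{\pm1}$ have entries in $\cO^{(1)}$, and the two right inverses have entries in $\cO_A^{(1)}\otimes\cO_B^{(1)}$. Put
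\[
\rho=|Q_A|\,\mathrm{rank}\,\cO_A^{(5)}+|Q_B|\,\mathrm{rank}\,\cO_B^{(5)},\qquad r=\max(m^2,2\rho+2).
\]
Let $\cE$ consist of the pairs $(Lk_{c'},Lk_c)$, where $c\neq c'$ are two cycles of $Q_A$, or two cycles of $Q_B$, and $L$ is their length. Finally, fix an $r$-separated $3$-group $Q_J$ and an $\cE$-generic function $\kappa$ on it.

\subsection{\textbf{The Three Representations}}

For a large constant $C_1$, choose an integer $e_J$ that is invertible in $K$ and satisfies $C_1\log n\leq e_J\leq C_1\log n+2$. Since $|Q_A|$ and $|Q_B|$ are coprime, we can write
\[
n=e_A|Q_A|+e_B|Q_B|+2e_J|Q_J|
\]
with $e_A$ and $e_B$ at least a constant multiple of $n$. We now apply Lemma \ref{L-special} four times, each time with $|Z|=O(n)$. In each application, $Z$ contains the roots of $f$, the roots of $y^H-1$, and the eigenvalues of $W$ on the representations already chosen.

First choose $A=M_A/h_AM_A$ and $B=M_B/h_BM_B$, with $\deg h_A=e_A$ and $\deg h_B=e_B$. For $V=A,J,B$ we write $n_V$ for the dimension, and $f_V$ for the characteristic polynomial of $W$ on $V$.

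Next let $J=J^+\oplus J^-$, where $J^\pm$ is a specialization of degree $e_J$ of $M^\pm_{\kappa,\pi_\pm}$. We have to choose $\pi_\pm$. For monic $P$ put $P^*(s)=s^{\deg P}P(1/s)$. Since $L>2r$, Lemma \ref{L-outer} shows that for any such specializations
\[
f_J^*(s)\equiv\pi_+(s)^{e_J}\pmod{s^{r+1}},\qquad
f_J(t)/f_J(0)\equiv\pi_-(t)^{e_J}\pmod{t^{r+1}}.
\]
The $e_J$-th power map is bijective on truncated power series with constant term $1$. Also, $f_0:=f_Af_Jf_B$ will have constant term $(-1)^n$, by Lemma \ref{L-special}(1). So we can choose $\pi_\pm$ to ensure that
\begin{equation}\label{outer}
t^{r+1}\mid f_0-f\qquad\text{and}\qquad\deg(f_0-f)\leq n-r-1 .
\end{equation}
Now choose $J^+$ and then $J^-$. For the latter, add to $Z$ all $\theta'$ such that $\theta^a=\theta'^{\,b}$ for some eigenvalue $\theta$ on $J^+$ and some $(a,b)\in\cE$. Note that $\cE$ is symmetric. The outcome is:
\begin{itemize}
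\item $F$ acts on $A,J,B$ with determinant $1$, and $W$ is regular on each of them;
\item $n_J=O(\log n)$, and $f$ is coprime to $f_0$;
\item $\theta^a\neq\theta'^{\,b}$ for all eigenvalues $\theta,\theta'$ of $W$ on $J$ and all $(a,b)\in\cE$.
\end{itemize}

\subsection{\textbf{The Links}}

Put $S_A=K[z]/h_A$ and $S_B=K[y]/h_B$. The spaces $A$ and $B$ consist of column vectors over these algebras. Using the trace forms, we identify $A^*$ and $B^*$ with row vectors. Let $A_u\subset A$ and $B_u^*\subset B^*$ be the $K$-spans of the images of the vectors with entries in $\cO_A^{(u)}$ and $\cO_B^{(u)}$, respectively.

Choose one point in each cycle. Let $\psi\in A_0$ and $\varphi\in B_0^*$ be the sums of the corresponding basis vectors. By Lemma \ref{L-special}(2), $\psi$ is a cyclic vector for $W$ on $A$, and $\varphi$ is one for the transpose of $W$ on $B^*$.

\begin{definition}
An operator $X$ with source $A$ is \emph{$u$-remote} if $XA_u=0$. An operator $X$ with target $B$ is \emph{$u$-remote} if $B_u^*X=0$. For $X\in\Hom(A,B)$ we require both. The same term applies to $\eta\in A^*$ and to $\beta\in B$, and to tuples of operators.
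\end{definition}

\begin{lemma}\label{L-links}
We have:
\begin{enumerate}
\item There is $N^0\in(A_2\otimes B_2^*)^d\subset\Hom(B,A)^d$ with $\partial N^0=\psi\varphi W^{-1}$.
\item Every $4$-remote $X\in\Hom(A,B)$ equals $\partial N$ for a $3$-remote $N$.
\item There is $u_1=O(\log n)$ such that every $u_1$-remote $X$ in $\Hom(A,J)$ or in $\Hom(J,B)$ equals $\partial N$ for a $5$-remote $N$.
\end{enumerate}
\end{lemma}

\subsection{\textbf{The Polynomials that a Link Produces}}

For $\eta\in A^*$ and $\beta\in B$ put
\[
P_\eta(t)=\eta\,\adj(t-W_A)\,\psi,\qquad P^\beta(t)=\varphi\,\adj(t-W_B)\,\beta ,
\]
where $\adj$ is the adjugate. By cyclicity, $\eta\mapsto P_\eta$ and $\beta\mapsto P^\beta$ are isomorphisms onto the polynomials of degree less than $n_A$ and $n_B$. Since $W^i\psi\in A_{|i|}$, expanding $P_\eta/f_A=\eta(t-W_A)^{-1}\psi$ at $0$ and at $\infty$ gives
\begin{equation}\label{depth}
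t^u\mid P_\eta\quad\text{and}\quad\deg P_\eta\leq n_A-u-2\qquad\text{if $\eta$ is $u$-remote.}
\end{equation}
Remoteness imposes no condition at other points:

\begin{lemma}\label{L-interp}
Let $D\in K[t]$ with $D(0)\neq0$, and suppose $u+\deg D=O(\log n)$. Then every residue class modulo $D$ contains some $P_\eta$ with $\eta$ $u$-remote, and some $P^\beta$ with $\beta$ $u$-remote.
\end{lemma}

Put $n'=n_A+n_B-2$ and $\cT=\mathrm{span}\{t^i:2\rho\leq i\leq n'-2\rho\}$.

\begin{proposition}\label{P-span}
The products $P^\beta P_\eta$, with $\beta$ and $\eta$ both $5$-remote, span a space that contains $\cT$.
\end{proposition}

The last three statements are proved in Appendix \ref{A-derive}.

\subsection{\textbf{Closing the Loop}}

On $A\oplus J\oplus B$ put $x_i'=(1+N_i)x_i$, where
\[
N=N^0+N^1+N^2+N^3 .
\]
Here $N^0$ is given by Lemma \ref{L-links}(1). The tuples $N^1$ in $\Hom(A,J)$ and $N^2$ in $\Hom(J,B)$ will be $5$-remote, and $N^3$ in $\Hom(A,B)$ will be $3$-remote.

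Each $g_j^{-1}g_{j'}N^0_i$ has image in $A_3$, and each $N^0_ig_j^{-1}g_{j'}$ lies in $A\otimes B_3^*$. So in a product $N_i\,g_j^{-1}g_{j'}N_{i'}$, only the term $N^2_i\,g_j^{-1}g_{j'}N^1_{i'}$ survives, and all such products with three factors $N$ vanish. In particular $N_i$ is nilpotent, so $x_i'\in SL_n(K)$. Formula (\ref{product}) becomes the exact identity
\[
w(x')=(1+\partial N+\Theta)W .
\]
Here $\Theta\in\Hom(A,B)$ is a signed sum of operators $g_jN^2_{i(j)}g_j^{-1}g_{j'}N^1_{i(j')}g_{j'}^{-1}$. It is $4$-remote, and it does not depend on $N^3$.

Put $u=\max(u_1+1,2\rho)$. Let $Y_1\in\Hom(A,J)$ and $Y_2\in\Hom(J,B)$ be any $u$-remote operators, and let $Y_3\in\Hom(A,B)$ be any $5$-remote operator. By Lemma \ref{L-links} we can solve, in this order,
\[
\partial N^1=Y_1W^{-1},\qquad\partial N^2=Y_2W^{-1},\qquad\partial N^3=Y_3W^{-1}-\Theta .
\]
We obtain
\begin{equation}\label{matrix}
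w(x')=\begin{pmatrix}W_A&0&\psi\varphi\\ Y_1&W_J&0\\ Y_3&Y_2&W_B\end{pmatrix}.
\end{equation}
This is a rank one perturbation of a block triangular matrix with characteristic polynomial $f_0$. Its own characteristic polynomial is therefore
\begin{equation}\label{charpoly}
f_0-\varphi\adj(t-W_B)\Big(Y_2\adj(t-W_J)Y_1+f_J\,Y_3\Big)\adj(t-W_A)\psi .
\end{equation}
It remains to make (\ref{charpoly}) equal to $f$.

\smallskip
\textbf{Step 1: modulo $f_J$.} By Lemma \ref{L-interp}, there are $u$-remote $\eta$ and $\beta$ with $P_\eta\equiv P^\beta\equiv1\pmod{f_J}$. Let $v$ be a cyclic vector for $W_J$, and choose $\lambda\in J^*$ with $\lambda\adj(t-W_J)v\equiv-f\pmod{f_J}$. Take $Y_1=v\eta$ and $Y_2=\beta\lambda$. Their contribution to (\ref{charpoly}) is $-\Pi$, where
\[
\Pi=P^\beta\cdot\lambda\adj(t-W_J)v\cdot P_\eta\equiv f_0-f\pmod{f_J}.
\]

\textbf{Step 2: the quotient.} By (\ref{outer}) and (\ref{depth}), the polynomial $f_0-f-\Pi$ is divisible by $t^{2\rho}$ and has degree at most $n-2\rho-2$. Hence $T=(f_0-f-\Pi)/f_J$ lies in $\cT$. By Proposition \ref{P-span}, there is a $5$-remote $Y_3$ with $\varphi\adj(t-W_B)Y_3\adj(t-W_A)\psi=T$. Now (\ref{charpoly}) equals $f$.

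\smallskip
\textbf{Step 3: regularity.} A root $\alpha$ of $f$ is not a root of $f_0$. So by (\ref{matrix}), $w(x')-\alpha$ differs from an invertible matrix by a matrix of rank one, and its kernel is a line. Thus $w(x')$ is regular.

\smallskip
The lower bounds that we required of $n$ do not depend on $K$ or $f$. Theorem \ref{T-reg} is proved.

\appendix

\section{\textbf{Proofs}}

\subsection{\textbf{Proofs for Section \ref{S-tools}}}\label{A-tools}

\subsubsection{\textbf{Proof of Lemma \ref{L-sep}}}

We first check the condition in $F$ itself, for all $k$. As $w$ is not a proper power, $\langle w\rangle$ is its own normalizer. In the Cayley tree, $w$ translates by $\ell$ along its axis, and the axis passes through the prefixes of $w$.

The $g_j$ with $j\in I$ are distinct prefixes, because $w$ is reduced. None equals $w$, because $w$ does not end in $x_1^{-1}$. So they lie in distinct $\langle w\rangle$-orbits, which settles the case $k=0$.

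Suppose $g_jw^k=w^ig_{j'}$ with $k\neq0$. Let $\epsilon$ be the edge from $1$ to $x_1$. The edges $g_j\epsilon$ and $g_jw^k\epsilon=w^ig_{j'}\epsilon$ lie on the axis. Thus $g_j$ carries a segment of the axis of length greater than $\ell$ into the axis. Then $g_jwg_j^{-1}$ agrees with $w$ or $w^{-1}$ at some vertex, so is equal to it. Hence $g_j\in\langle w\rangle$, and then $g_{j'}\in\langle w\rangle$, which gives $j=j'=1$.

For $|k|\leq r$, we have finitely many elements $\gamma$ to keep out of $\langle w\rangle$, and each satisfies $[\gamma,w]\neq1$. Free groups are residually $p$ for every prime $p$. So there is a $p$-group quotient in which these commutators, as well as $w,w^2,\dots,w^{2r}$, are non-trivial. \qed

\subsubsection{\textbf{Proof of Lemma \ref{L-private}}}

Fix $p_0\in c$ and try $p=w^kp_0$ with $0\leq k\leq m^2$. For a fixed $j\in I\smallsetminus\{1\}$, separation says that the points $g_jw^kp_0$ lie in pairwise distinct cycles, all different from $c$. So at most $m(m-1)$ values of $k$ fail. \qed

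\subsubsection{\textbf{Proof of Lemma \ref{L-weights}}}

The $k_c$ are linear forms in $\kappa$. Given $c$ and any other cycle $c'$, let $\kappa$ be the indicator function of a point provided by Lemma \ref{L-private}. Then $k_c=1$ and $k_{c'}=0$. So the forms are non-zero and pairwise non-proportional.

Take a small ball in $\mathbb R^Q$ on which all the forms are bounded away from zero. Only finitely many elements of $\Gamma\fP$ can occur as ratios $k_c/k_{c'}$ on this ball. Choose a rational point of the ball off the corresponding hyperplanes, and clear denominators. \qed

\subsubsection{\textbf{Proof of Lemma \ref{L-onto}}}

Write $M=M_\kappa(z_0)$. A functional on $\Hom(V,M)$ has the form $X\mapsto\tr(\xi X)$ with $\xi\in\Hom(M,V)$. Suppose it vanishes on the image of $\partial$. By (\ref{cobound}), $\xi$ commutes with $W$. So $\xi$ vanishes on the block of every cycle that does not resonate.

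Let $c$ resonate, and apply Lemma \ref{L-private} to $c$ and the other resonating cycles. For $\eta\in V^*$ take $N=(e_p\eta,0,\dots,0)$. Then
\[
0=\tr(\xi\,\partial N)=\sum_{j\in I}\varepsilon_j\,\eta(g_j^{-1}\xi g_je_p)=\eta(\xi e_p),
\]
since $g_je_p$ is a multiple of $e_{g_jp}$. Hence $\xi e_p=0$, and $\xi$ vanishes on the block of $c$. Thus $\xi=0$.

The second assertion follows from the first, because $\Hom(M,V)=\Hom(V^*,M^*)$ and $M^*=M_\kappa(z_0^{-1})$. \qed

\subsubsection{\textbf{Proof of Proposition \ref{P-pair}}}

Take $Q_A$ and $Q_B$ from Lemma \ref{L-sep}, with cycle lengths $L_A$ and $L_B$. We write $c,c'$ for cycles of $Q_A$ and $\gamma,\gamma'$ for cycles of $Q_B$. Choose a generic function on $Q_A$. Then apply Lemma \ref{L-weights} to $Q_B$, with $\Gamma=\{k_c/k_{c'}\}$, which contains $1$. We get a generic function $\kappa^0$, with exponents $k^0_\gamma$, such that the integers
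\[
L_A(k^0_\gamma k_{c'}-k^0_{\gamma'}k_c),\qquad\gamma\neq\gamma',
\]
are non-zero for all $c,c'$. Let $H\geq1$ be a common multiple of them.

Now add a large integer $s$ to the value of $\kappa^0$ at $1\in Q_B$. By (\ref{kc}), this adds $\varepsilon_js$ to the exponent of each of the $m$ distinct cycles $\langle w\rangle g_j$, $j\in I$, and changes no other exponent. The new function is generic for all $s$ outside a set of density zero. Indeed, the ratio of two changed exponents tends to $\pm1$ and differs from $1$. The ratio of a changed and an unchanged exponent lies in $\fP$ only on a set of density zero, since prime powers have density zero. So we can choose $s$ for which the function is generic and $k_{\langle w\rangle}$ is divisible by two distinct primes larger than $H$. This defines $M_B$.

(1) Let $(z_0,y_0)$ be a point of $\cO_A\otimes\cO_B$ in an algebraically closed field. Suppose two distinct unchanged cycles $\gamma,\gamma'$ of $M_B(y_0)$ resonate with $M_A(z_0)$. Then, for some $c,c'$,
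\[
y_0^{L_Ak^0_\gamma}=z_0^{L_Bk_c},\qquad y_0^{L_Ak^0_{\gamma'}}=z_0^{L_Bk_{c'}} .
\]
Eliminating $z_0$ gives $y_0^H=1$, which is excluded. So at most $m+1$ cycles resonate, and by Lemma \ref{L-onto} both maps $\partial$ are surjective at this point. Their cokernels are finitely generated and vanish at every point, so they are zero. The targets are free modules, so right inverses exist.

(2) For $M_A$, solve $z^{k_c}=\alpha^{L_A}$. For $M_B$, one of the two primes is different from the characteristic. So $y^{k_{\langle w\rangle}}=\alpha^{L_B}$ has more than $H$ solutions in $\Kb^*$, and one of them satisfies $y^H\neq1$. \qed

\subsubsection{\textbf{Proof of Lemma \ref{L-outer}}}

Let $v$ be the basis vector at $1\in Q$. Given $a_k\in K$ for $0<|k|\leq r$, let $\lambda$ be the functional that is supported on the points $w^k$, $0<|k|\leq r$, and satisfies $\lambda(W^kv)=a_k$. Put $N=v\lambda$.

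By separation, $g_jw^k\neq g_{j'}$ in $Q$ for $j,j'\in I$ and $0<|k|\leq r$. So $Ng_j^{-1}g_{j'}N=0$, and in particular $1+N$ is unipotent. Replace $x_1$ by $(1+N)x_1$. By (\ref{product}), this replaces $W$ by
\[
\Big(1+N+\sum_{j\in I\smallsetminus\{1\}}\varepsilon_jg_jNg_j^{-1}\Big)W .
\]
The terms of the sum map blocks $\langle w\rangle g_jw^k$, with $j\neq1$ and $k\neq0$, to blocks $\langle w\rangle g_j$, with $j\neq1$. By separation, these two sets of cycles are disjoint, and neither contains $c_0$. So the new operator is block triangular, and only the diagonal block of $c_0$ has changed.

That block is $W+v\lambda W$, and $v$ is still a cyclic vector for it. Put $\zeta=z^{k_{c_0}}$. As $W^Lv=\zeta v$, its characteristic polynomial is
\[
t^L-\zeta-\sum_{i=1}^{L}t^{L-i}\lambda(W^iv)
=t^L-\sum_{k=1}^ra_kt^{L-k}-\zeta\Big(1+\sum_{k=1}^ra_{-k}t^k\Big).
\]
Use only the $a_k$ with $k>0$ for $M^+_{\kappa,\pi}$, and only those with $k<0$ for $M^-_{\kappa,\pi}$. \qed

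\subsubsection{\textbf{Proof of Lemma \ref{L-special}}}

We choose $h$ so that the product of its roots is $1$. Since $|Q|$ is odd, $F$ acts on $Q$ by even permutations. So each $x_i$ has determinant a power of $z$ on $M$, and (1) follows.

Let $\chi_c(t,z)$ be the characteristic polynomial of the diagonal block of $c$. There is a valuation $\mathrm v$ on an algebraic closure of $K(z)$, lying over $z=0$ or $z=\infty$, such that every root of every $\chi_c$ has valuation $k_c\mathrm v(z)/L$. This is clear for $M_\kappa$. For $M^+_{\kappa,\pi}$ take $\mathrm v(z^{k_{c_0}})<0$, and for $M^-_{\kappa,\pi}$ take $\mathrm v(z^{k_{c_0}})>0$. In particular, no root is constant. So the conditions involving $Z$ exclude only $O(|Z|)$ values of each $z_i$.

For $(a,b)\in\cE\cup\{(1,1)\}$ and cycles $c,c'$, consider
\[
\Phi(z,z')=\prod_{\chi_c(\theta,z)=0}\ \prod_{\chi_{c'}(\theta',z')=0}(\theta^a-\theta'^{\,b}).
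\]
This is a Laurent polynomial over $K$ of bounded degree. Call $\Phi$ \emph{exceptional} if $(a,b)=(1,1)$ and $c=c'$. The remaining requirements are that $\Phi(z_i,z_j)\neq0$ for all $\Phi$ and all $i,j$, except when $\Phi$ is exceptional and $i=j$. The exceptional $\Phi$ also force the $z_i$ to be distinct.

Let $l$ be $1$ or a prime power. Compare valuations, and use that $\kappa$ is $\cE$-generic. We find that
\begin{equation}\label{nonzero}
\Phi(z,z^l)\neq0\quad\text{and}\quad\Phi(z^l,z)\neq0\quad\text{in }K[z^{\pm1}],
\end{equation}
unless $\Phi$ is exceptional and $l=1$.

Suppose $K$ is infinite and $e\geq3$. By (\ref{nonzero}) with $l=1,2$, our requirements define a dense open subset of the torus $\prod z_i=1$. This subset has a $K$-point.

Suppose $K=\Fq$. We take the $z_i$ to be the conjugates of an element $z\in\mathbb F_{q^e}$ of norm $1$. There are at least $q^{e-1}$ such elements. Every ordered pair of conjugates is conjugate to $(z,z^{q^i})$ or $(z^{q^i},z)$, with $0\leq i\leq e/2$. So, by (\ref{nonzero}), only $O(eq^{e/2}+e|Z|)$ elements $z$ fail. This is less than $q^{e-1}$ when $e\geq C\log(|Z|+2)$. \qed

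\subsection{\textbf{Proofs for Section \ref{S-derive}}}\label{A-derive}

\subsubsection{\textbf{Proof of Lemma \ref{L-links}}}

The spaces $\Hom(B,A)$ and $\Hom(A,B)$ consist of matrices over $S_A\otimes_KS_B$. As $F$-modules, they are obtained by base change from the modules in Proposition \ref{P-pair}(1). So the right inverses given there apply to them.

(1) The entries of $\psi\varphi W^{-1}$ come from $\cO_A^{(1)}\otimes\cO_B^{(1)}$. Its image under the right inverse has entries from $\cO_A^{(2)}\otimes\cO_B^{(2)}$.

(2) In $S_A$ or $S_B$, let $\cO^{(u)\perp}$ be the annihilator of the image of $\cO^{(u)}$ under the trace form. An operator in $\Hom(A,B)$ is $u$-remote exactly when its entries lie in $\cO_A^{(u)\perp}\otimes\cO_B^{(u)\perp}$. We have
\begin{equation}\label{perp}
\cO^{(u')}\cdot\cO^{(u+u')\perp}\subset\cO^{(u)\perp}.
\end{equation}
So the right inverse sends $4$-remote operators to $3$-remote ones.

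(3) Let $z_0\in\Kb^*$. If two distinct cycles $c,c'$ of $M_A(z_0)$ resonated with $J$, we would have $\theta^L=z_0^{k_c}$ and $\theta'^{\,L}=z_0^{k_{c'}}$ for eigenvalues $\theta,\theta'$ on $J$. Then $\theta^{Lk_{c'}}=\theta'^{\,Lk_c}$, contrary to the choice of $J$. So, by Lemma \ref{L-onto}, $\partial$ is surjective on $\Hom(M_A(z_0),J)$ for every $z_0$.

Over $K[z^{\pm1}]$, this map is a matrix of size $O(n_J)$ with entries of bounded degree. Its maximal minors have degree $O(n_J)$ and no common zero in $\Kb^*$. So a linear combination of them equals $1$. The coefficients can be taken of degree $O(n_J)$, by reducing all but one of them modulo a fixed non-zero minor. Cramer's rule now gives a right inverse with entries of degree $O(n_J)=O(\log n)$, and (\ref{perp}) finishes the proof. The same argument applies to $\Hom(J,B)$. \qed

\subsubsection{\textbf{Proof of Lemma \ref{L-interp}}}

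We treat $A$. The argument for $B$ is the same, with rows in place of columns. Write $\cO=\cO_A\otimes K$ and $W=W_A$, and assume $\deg D\geq1$.

Let $\mu$ be a functional on $K[t]$ that vanishes on the multiples of $D$, and on all $P_\eta$ with $\eta$ $u$-remote. We must show that $\mu=0$. Apply $\mu$ to the coordinates of $\adj(t-W)\psi$ to get a vector $v\in A$. Then $\eta(v)=\mu(P_\eta)$ for all $\eta$, so $v\in A_u$.

Put $G(t,s)=(D(t)-D(s))/(t-s)$. Since $(t-W)\adj(t-W)=f_A(t)$, we have
\[
D(W)v=\mu\big((D(W)-D(t))\adj(t-W)\psi\big)=-\mu\big(G(t,W)f_A(t)\psi\big)=R(W)\psi
\]
for a polynomial $R$ with $\deg R<\deg D$. Lift $v$ to $\tilde v\in\cO^{Q_A}$ with entries in $\cO^{(u)}$. The vector $D(W)\tilde v-R(W)\psi$ has entries in $\cO^{(u+\deg D)}$. This space embeds in $S_A$, because $e_A$ is of order $n$. Hence
\[
D(W)\tilde v=R(W)\psi\qquad\text{in }\cO^{Q_A}.
\]
Every non-zero polynomial in $W$ is injective on $\cO^{Q_A}$, because all $k_c$ are non-zero.

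Suppose $R\neq0$. Cancelling the greatest common divisor gives $D_1(W)\tilde v=R_1(W)\psi$, with $D_1$ non-constant and coprime to $R_1$. Let $\alpha$ be a root of $D_1$; it is non-zero. By Proposition \ref{P-pair}(2), there is a point of $\cO$ at which some block of $W$ has a left eigenvector $\lambda$ with eigenvalue $\alpha$. The component of $\psi$ in this block is a cyclic vector, so $\lambda(\psi)\neq0$. Applying $\lambda$ at this point gives $0=R_1(\alpha)\lambda(\psi)$, a contradiction.

So $R=0$, and hence $\tilde v=0$. Then $\mu$ vanishes on all $P_\eta$, that is, on all polynomials of degree less than $n_A$. As $\deg D\leq n_A$, we get $\mu=0$. \qed

\subsubsection{\textbf{Proof of Proposition \ref{P-span}}}

Let $\omega$ be a functional on the polynomials of degree at most $n'$ that vanishes on all the products in question. We must show that $\omega(\cT)=0$.

Consider the bilinear form $\omega(PP')$, for $\deg P<n_A$ and $\deg P'<n_B$. It vanishes on a pair of subspaces whose codimensions add up to at most $\rho$. So its rank is at most $\rho$. Hence there is a polynomial $\Delta\neq0$ of degree at most $\rho$ with $\omega(\Delta t^j)=0$ for all $j<n_B$. We claim that
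\begin{equation}\label{recurrence}
\omega(\Delta t^j)=0\qquad\text{for all }j\leq n'-2\rho .
\end{equation}
If not, let $j_0$ be the first index where this fails, so that $n_B\leq j_0\leq n'-2\rho$. For $0\leq i,k\leq\rho$ put
\[
P_i=\Delta t^{j_0-n_B+1+i},\qquad P'_k=t^{n_B-1-k}.
\]
These have degrees less than $n_A$ and $n_B$. The matrix $\omega(P_iP_k')=\omega(\Delta t^{j_0+i-k})$ is triangular with non-zero diagonal. So it has rank $\rho+1$, a contradiction.

Write $\Delta=t^aD$ with $D(0)\neq0$. An element of $\cT$ that is divisible by $D$ is divisible by $\Delta$, so by (\ref{recurrence}) it is killed by $\omega$. Now take any $T\in\cT$. By Lemma \ref{L-interp}, there are $(2\rho+5)$-remote $\eta$ and $\beta$ with $P_\eta\equiv T$ and $P^\beta\equiv1\pmod D$. By (\ref{depth}), $P^\beta P_\eta\in\cT$. Therefore $\omega(T)=\omega(P^\beta P_\eta)=0$. \qed

\end{document}
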